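\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Vb}{\overline V^{\,ss}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\oo}{\mathfrak o}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}
\title{REDUCTIONS OF GALOIS REPRESENTATIONS OF TAME SUPERCUSPIDAL TYPE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime larger than an absolute constant. We compute the semisimplified mod $p$ reduction of the two-dimensional potentially crystalline representations of $G_{\Q_p}$ of tame supercuspidal type, for every weight $k\ge2$, every such type and every Hodge filtration. The proof expands the periods as Hahn series and studies the resulting interpolation problem.
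\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be an odd prime. Our subject is the reduction modulo $p$ of the two-dimensional de Rham representations of $G_{\Q_p}$ whose inertial type is tame and supercuspidal.

Most known reductions are those of trianguline representations. Crystalline representations have been treated for small weight \cite{Bre03}, small slope \cite{BG09,BGR18} and large slope \cite{BLZ04,BL22}. The ghost theorem \cite{LTXZ} gives the slopes at which a generic reducible reduction occurs. For semi-stable representations, see \cite{BM02,CG23,BLL23}.

Representations of tame supercuspidal type are not trianguline. They come from newforms whose component at $p$ is a supercuspidal of depth zero. Savitt \cite{Sav05} determined their reductions in weight $2$. When the type is generic and the weight is small compared with $p$, their deformation rings are described by the local models of \cite{LLLM}. In arbitrary weight, Rozensztajn \cite{Roz20} and Colmez--Dospinescu--Nizio\l{} \cite{CDN} showed that the filtrations with a given reduction form an open subset of $\mathbb P^1$ of a simple shape, but this subset had not been identified. We identify it, with no condition on the weight or the type.

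Here is the notation. Let $v(p)=1$, $\varpi=-p$ and $\pi=\varpi^{1/(p^2-1)}$. Let $\omega$ be the mod $p$ cyclotomic character and $\omega_2$ the fundamental character of level $2$. We write $\ind(\omega_2^s)$ for the induced representation with determinant $\omega^s$, and $\mu_\lambda$ for the unramified character with value $\lambda$ on geometric Frobenius. Fix $k\ge2$ and an integer $m$ with $p+1\nmid m$. Put $h=k-1$ and $a=m/(p+1)$. For $L\in\overline\Q_p^\times$, let $V=V_{k,m,L}$ be the space of pairs $(\pi^mf_1,\pi^{pm}f_2)$ with $f_i\in B^+_{\rm cris}\otimes_{\Q_p}\overline\Q_p$ and
\begin{equation}\label{eq:V}
\varphi f_1=f_2,\qquad \varphi f_2=-p^hf_1,\qquad \pi^mf_1+L\pi^{pm}f_2\in\Fil^hB_{\rm dR}\otimes\overline\Q_p .
\end{equation}
By \cite{CF00} and \cite[5.3.7]{Fon94}, $V$ is two-dimensional and potentially crystalline. Its Hodge--Tate weights are $(0,k-1)$, its type lifts $\omega_2^m\oplus\omega_2^{pm}$, and $\det\Vb=\omega^{h+m}$. Up to twist, the $V_{k,m,L}$ exhaust the representations of tame supercuspidal type with distinct weights \cite{GM09}, apart from those with $L=0,\infty$. The latter are induced from characters, so their reductions are known.

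For $1\le n\le h$ put
\[
\nu_n=h-n+\Bigl\lceil\frac{m+2n-h}{p+1}\Bigr\rceil,\qquad e_n=\nu_n-a,\qquad
L_n=(-1)^h\varpi^{-\nu_n}\binom{e_n-1}{h-n}\Big/\binom{e_n-1}{n-1}.
\]
Set $L_n=\infty$ for $n\le0$ and $L_n=0$ for $n>h$. A \emph{centre} is a number $c\in\frac12\Z$ with $2c\equiv h-m\bmod(p+1)$. Its \emph{depth} is $v(h-2c)$. Put $c^-=\lfloor c\rfloor$, $c^+=\lceil c\rceil+1$ and $P_c=L_{c^-}L_{c^+}$.

We \emph{fold} $L$ as follows. Start with $u=L$ and the list of centres in $[1,h-1]$. While the list is not empty, choose a deepest centre $c$ in it and make one of two moves.
\begin{itemize}
\item If $v(u^2)\le v(P_c)$, move left: replace $u$ by $u+P_c/u$ and delete the centres $\ge c$.
\item If $v(u^2)\ge v(P_c)$, move right: replace $u$ by $(1/u+u/P_c)^{-1}$ and delete the centres $\le c$.
\end{itemize}
All choices are allowed. At the end, let $c_0$ be the largest centre which is less than $1$ or was deleted in a move to the right, and let $c_1$ be the next centre. The $L_i\ne0,\infty$ with $c_0^+\le i\le c_1^-$ have strictly increasing valuations.

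\begin{theorem}\label{main}
There is an absolute constant $p_0$ such that the following holds for $p\ge p_0$ and all $k,m,L$. Let $(u,c_0,c_1)$ be obtained by folding $L$, and let $i$ range over $c_0^+\le i\le c_1^-$.

\medskip\noindent\textbf{Case $v(u)\ne v(L_i)$ for all $i$:}
\[
\Vb\cong\ind\bigl(\omega_2^{\,m+n+p(h-n)}\bigr),\qquad n=\lceil c_0\rceil+\#\{i: v(L_i)<v(u)\}.
\]
\noindent\textbf{Case $v(u)=v(L_i)$:}
\[
\Vb\cong\mu_\lambda\,\omega^{\nu_i}\oplus\mu_{\lambda^{-1}}\,\omega^{h+m-\nu_i},\qquad
\begin{cases}
\lambda+\lambda^{-1}=\overline{L_i/u},&\text{if } i=c_0+1,\\
\lambda+\lambda^{-1}=\overline{u/L_i},&\text{if } i=c_1,\\
\lambda=\overline{u/L_i},&\text{otherwise.}
\end{cases}
\]
\end{theorem}

The constant $p_0$ is effective, but we have not computed it, and we prove nothing for smaller primes. One consequence is an analogue of the Breuil--Buzzard--Emerton conjecture on integrality of slopes.

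\begin{cor}\label{cor}
If $p\ge p_0$, $k+m$ is even and $v(L)\notin\Z$, then $\Vb$ is irreducible.
\end{cor}

Like \cite{Bre03,BG09}, the proof eliminates possible constituents by explicit test functions. However, it works directly with periods and does not use the Local Langlands Correspondence. We expand $f_1,f_2$ as Hahn series (cf.\ \cite{Poo93,Ked01}) along the Kummer tower. The filtration then says that certain moments of the coefficients vanish, which is the classical Pad\'e problem for $z^a$. Lagrange interpolation and Frobenius together define an operator on the coefficients. When this operator contracts away from a few exponents, those exponents give $\Vb$. Section~\ref{sec:basics} sets this up. Each centre contributes a small denominator, and Section~\ref{sec:fold} removes it at the cost of one move. Section~\ref{sec:near} reduces to a single centre, and Sections~\ref{sec:2}--\ref{sec:0} treat the three remaining cases.

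Folding is invisible in weight $2$. In higher weight the sequence $v(L_n)$ drops at deep centres, in a way that resembles the near-Steinberg ranges of \cite{LTXZ}. The reduction can then depend on arbitrarily many digits of $L$; see Section~\ref{sec:ex}.

\section{Basics}\label{sec:basics}

The letter $C$ denotes positive absolute constants, and $O(w)$ a real number of absolute value at most $Cw$. We assume that $p$ is large compared with these constants. We write $\mm$ for the set of elements of positive valuation. Fix compatible powers $\varpi^y$ for $y\in\Q$, and put $q^y=\varpi^{(p-1)y}$.

\subsection{Periods as Hahn series}
A \emph{point} is a rational number $y$ together with a \emph{kind} $i\in\{1,2\}$. Its \emph{class} in $\Q/\Z$ is $y$ if $i=1$, and $y+a$ if $i=2$.

\begin{prop}\label{prop:hahn}
There are a complete discretely valued field $F$, a unit $\lambda\in F$ and numbers $f_i(y)$, not all zero, such that
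\begin{gather}
f_2(py)=\lambda L\varpi^aq^yf_1(y),\qquad f_1(py)=-\lambda p^{-h}L^{-1}\varpi^{-a}q^yf_2(y),\label{eq:frob}\\
\sum_{(i,y)\text{ in a given class}}f_i(y)P(y)=0\qquad\text{for all polynomials $P$ of degree }<h.\label{eq:mom}
\end{gather}
We have $f_i(y)=0$ for $y<0$, $v(f_i(y))\ge y/2$ for large $y$, and $f_i(y)\in\varpi^\theta F$ in the class $\theta$. For each $s$, the set $\{y:v(f_i(y))\le s\}$ is well-ordered.

Moreover, the $f_i$ are supported on a set of classes, called \emph{occupied}, with two properties. A point $y$ has occupied class if and only if the point $py$ of the other kind does. If the class $(s-m)/(p^2-1)$ is occupied, with $s\in\Z$, then
\begin{equation}\label{eq:read}
\Vb\cong\ind(\omega_2^s)\ \text{ if }p+1\nmid s,\qquad
\Vb\cong\mu_{\bar\lambda^{-1}}\omega^\nu\oplus\mu_{\bar\lambda}\omega^{h+m-\nu}\ \text{ if }s=(p+1)\nu.
\end{equation}
\end{prop}

\begin{proof}
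Embed $\mathbb C_p^\flat$ in the Hahn field $\Fb((\mathsf t^{\Q}))$ so that $\mathsf t=\varpi^\flat$ and $(\mathsf t^{1/(p^2-1)})^\sharp=\pi$. The group $\Sigma=\mathrm{Hom}(\Q/\Z[1/p],\Fb^\times)$ acts on the monomials, and Frobenius $\mathrm{Fr}$ acts on the coefficients. These automorphisms fix the $\mathsf t^{1/p^j}$, so they define elements of $G_{\Q_p}$. The group $\Sigma$ maps onto tame inertia, and $\mathrm{Fr}$ is an arithmetic Frobenius fixing $\pi$.

Put $Z^y=[\mathsf t^y]$. The Witt ring of $\Fb[[\mathsf t^{\Q_{\ge0}}]]$ is the $p$-adic completion of $W(\Fb)[[Z^{\Q_{\ge0}}]]$, and $A_{\rm cris}$ lies in the completion of $A_{\inf}[Z/p]$. Hence $f_i=\sum_{y\ge0}c_{i,y}Z^y$, where the sets $\{y:v(c_{i,y})+y\le s\}$ are well-ordered and bounded.

Take an eigenvector of $\mathrm{Fr}$ in $V$, with eigenvalue $\lambda$. Map the $c_{i,y}\in W(\Fb)\otimes\overline\Q_p$ to $\mathbb C_p$ by multiplication. The images are not all zero, because $\mathrm{Fr}\,c_{i,y}=\lambda c_{i,y}$. Put $f_1(y)=\varpi^yc_{1,y}$ and $f_2(y)=L\varpi^{y+a}c_{2,y}$. The first two equations of \eqref{eq:V} give \eqref{eq:frob}, and this gives the growth condition.

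Let $z=Z/\varpi$. In $B_{\rm dR}^+$ we have $\pi^{(p-1)m}=Z^az^{-a}$, where $z^{-a}$ is the binomial series in $z-1$. Separate the last condition of \eqref{eq:V} according to the exponent of $Z$ modulo $\Z$. For each class $\theta$ we get $\sum f_i(y)z^{y-\theta}\equiv0\bmod(z-1)^h$. This is \eqref{eq:mom}.

On the coefficients in the class $\theta$, the group $\Sigma$ acts as it does on $Z^{\theta+m/(p^2-1)}$. In particular $\Sigma$ acts semisimply on $V$. Call $\theta$ occupied if this character occurs in the $\Sigma$-span of our eigenvector. That span is stable under $\mathrm{Fr}$, which gives the first property. If an occupied character has level one, the corresponding component of our vector is a common eigenvector of $\Sigma$ and $\mathrm{Fr}$. Since $\Vb$ is tame with determinant $\omega^{h+m}$, \eqref{eq:read} follows.
\end{proof}

We enlarge $F$ by finite extensions without comment.

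\subsection{Useful lemmas}
For a set $S$ of $h+1$ points in one class, put $\Pi'_S(y)=\prod_{z\in S\setminus\{y\}}(y-z)$ and $[y:y']_S=\Pi'_S(y')/\Pi'_S(y)$. Up to a scalar, the only solution of \eqref{eq:mom} supported on $S$ is $1/\Pi'_S$.

\begin{lemma}\label{lem:cycle}
Let $1\le n\le h$.
\begin{enumerate}
\item If $S$ consists of $n$ consecutive points of kind $1$ starting at $y$, and $h-n+1$ of kind $2$ ending at $y+e_n$, then $L_n^{-1}=\varpi^{\nu_n}[y:y+e_n]_S$.
\item If $S'$ consists of $h-n+1$ consecutive points of kind $2$ starting at $y'$, and $n$ of kind $1$ ending at $y'+h-e_n$, then $L_n=(-1)^{h+1}\varpi^{-\nu_n}[y':y'+h-e_n]_{S'}$.
\item We have $V_{k,m,L}\cong V_{k,pm,L'}$ with $L'=-p^{-h}\varpi^{-m}/L$. The constants attached to $pm$ satisfy $L'/L'_{h+1-n}=L_n/L$. This symmetry exchanges left and right, and preserves Theorem~\ref{main}.
\end{enumerate}
\end{lemma}

\begin{proof}
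Multiplying out gives $[y:y+e]_S=(-1)^h\binom{e-1}{n-1}/\binom{e-1}{h-n}$. Replacing $e$ by $h-e$ multiplies this by $(-1)^{h-1}$. This proves (1) and (2). For (3), use $(f_1,f_2)\mapsto(f_2,-p^hf_1)$. We have $\nu'_{h+1-n}=h+m-\nu_n$ unless $n-\frac12$ is a centre. In that case $\nu_n$ must first be lowered by one, which does not change $L_n$.
\end{proof}

For $c\in\frac12\Z$ put $x_c=(h-2c)/(p+1)$. Thus $c$ is a centre if and only if $x_c\in a+\Z$, and its depth is $N=v(x_c)$. Its \emph{distance} from $n$ is $w=|x_c-x_n|$. If another centre $c'$ is at least as deep as $c$, then
\begin{equation}\label{eq:sep}
p^N\le|x_c-x_{c'}|.
\end{equation}
For $c\le n$, put $H=h/2$ and
\[
M=\max\{v(H+l):l\in c+\Z,\ |l|<n-c\},\qquad M'=\min(M,N).
\]
We take $M=0$ if there is no such $l$.

\begin{lemma}\label{lem:width}
Let $c$ be a centre, $x=x_c$, $1\le i\le h-1$ and $r=2(i-c)$. Then
\[
\frac{L_{i+1}}{L_i}=-i(h-i)\cdot\begin{cases}1/(x(1+px)),&r=-1,\\ 1/(px^2),&r=0,\\ p/((px-r)(px-r+1)),&1\le r\le p-1.\end{cases}
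\]
If $1\le c\le n-1\le h-1$ and no centre between $c$ and $n$ is deeper than $c$, then
\begin{equation}\label{eq:width}
v(L_n^2/P_c)\ge(p+1)w-3+2M'-2N-8\lfloor w\rfloor .
\end{equation}
\end{lemma}

\begin{proof}
If $\nu_{i+1}=\nu_i$, the ratio is $i(h-i)/((e_i-i)(e_i-h+i))$. If $\nu_{i+1}=\nu_i-1$, it is $\varpi i(h-i)/((e_i-i)(e_i-i-1))$. Now $e_i=h-i-x$ for $r=-1,0$, and $e_i=h-i-x+1$ otherwise. This gives the formula.

Write $L_n^2/P_c$ as a product of $(p+1)w-1$ such ratios. Each has valuation $1+v(i(h-i))$, except for a loss near the centres. The loss at $c$ is $2(N+1)$. At the $j$-th centre after $c$ it is at most $4(v(j)+1)$, for a total of at most $8\lfloor w\rfloor$. Finally $c+l\equiv h-(c-l)\equiv H+l\bmod p^N$, so the factors $i(h-i)$ contribute at least $2M'$.
\end{proof}

\subsection{Interpolation}
Fix $0\le n\le h$. Let $0\le r\le p$ be the residue of $m+2n-h$ modulo $p+1$, and put $\delta=r/(p+1)$. Define four points, the \emph{edges}, each of the kind given by its index:
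\[
B_1=\frac H{p-1}+\frac{x_n}2,\quad B_2=B_1-x_n,\quad T_1=pB_2=B_1+n,\quad T_2=pB_1=B_2+h-n .
\]
The \emph{window} consists of the points of kind $i$ in $[B_i,T_i)$, for $i=1,2$. It has exactly $h$ points in each class. Let $S_1$ be the set of points in the class of $B_1$ lying in $[B_1,T_1]$ or $(B_2,T_2]$, according to kind. Let $S_2$ be the set of points in the class of $B_2$ lying in $[B_1,T_1)$ or $[B_2,T_2]$.

Choose $\vartheta\in F^\times$. Put $\vartheta_1=\vartheta$, $\vartheta_2=1$, $\alpha=n\vartheta$ and $\beta=(h-n)/\vartheta$. Our \emph{variables} are
\[
b_i(j)=\vartheta_i\Pi'_{S_i}(B_i)f_i(B_i+j),\qquad t_i(j)=\vartheta_i\Pi'_{S_i}(T_i)f_i(T_i+j)\qquad(j\in\Q).
\]
Each has an edge, an \emph{offset} $j$ and a point. The $b_i(j)$ with $j<0$ and the $t_i(j)$ with $j\ge0$ are \emph{outside} variables. The others are \emph{inside} variables.

In $\prod_i[B_i:T_i]_{S_i}$ the differences of points of different kinds cancel, so this product is $(-1)^h$. Hence \eqref{eq:frob} becomes
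\begin{equation}\label{eq:F}
t_2(pj)=\lambda\gamma q^jb_1(j),\qquad t_1(pj)=-\lambda\gamma^{-1}q^jb_2(j).
\end{equation}
Here $\gamma=\gamma(L)$, where $\gamma(u)=u\varpi^aq^{B_1}\Pi'_{S_2}(T_2)/(\vartheta\Pi'_{S_1}(B_1))$. Each equation links an inside and an outside variable.

Let $Q,Q'$ be edges. A \emph{wall} of $Q'$ seen from $Q$ is an offset $j$ such that $Q+j$ is in the class of $Q'$, where $j\ne0$ if $Q'=Q$. Its \emph{label} is $Q+j-Q'$. It is \emph{mixed} if one of $Q,Q'$ is a $B$ and the other a $T$, and \emph{pure} otherwise. A wall at $0$ counts as positive if $Q'$ follows $Q$ in the list
\begin{equation}\label{eq:list}
B_1,\ T_1,\ B_2,\ T_2,
\end{equation}
and as negative otherwise. A variable $A$ with edge $Q$ and offset $j$ \emph{passes} the positive walls $\le j$ if $j\ge0$, and the negative walls $>j$ if $j<0$. Let $\Omega(A)$ be the product of the mixed labels that it passes, divided by the product of the pure ones.

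\begin{lemma}\label{lem:K}
Under \eqref{eq:mom}, each inside variable $A$ equals $\sum K(A,A')A'$, summed over the outside variables in its class. Here
\[
K(A,A')=\frac{\vartheta_i}{\vartheta_{i'}}\cdot\frac{\Omega(A)\Omega(A')}{y-y'},
\]
where $y,y'$ are the points of $A,A'$ and $i,i'$ their kinds. If one variable is a $b$ and the other a $t$, then $\pm(y-y')$ is a mixed label passed by one of them, and it is to be cancelled first.
\end{lemma}

\begin{proof}
Let $G(y)=\prod(y-z)$, over the points $z\ne y$ of the window in the class of $y$. For $y$ in the window, apply \eqref{eq:mom} to the Lagrange polynomial of $y$. This gives $G(y)f_i(y)=\sum G(y')f_{i'}(y')/(y-y')$, summed over the $y'$ not in the window.

As $y$ increases through a wall with non-zero label, $G(y)$ is multiplied by the label if $Q'$ is a $B$, and divided by it if $Q'$ is a $T$. With the convention \eqref{eq:list}, $G(y)/\Pi'_{S_i}(Q)$ is therefore $\Omega(A)^{-1}$ for inside variables and $\Omega(A)$ for outside ones, zero labels being omitted. This proves the formula for $y$ in the window.

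If $A,A'$ are a $b$ and a $t$ with offsets $j,j'$, then either $A$ passes the wall at $j-j'$, or $A'$ passes the wall at $j'-j$. This is the last assertion. Finally, suppose that the point of $A$ is not in the window. Then $A$ passes a zero label, and the formula just expresses $A$ through the outside variable with the same point.
\end{proof}

Suppose that $r\le p-1$. Put $x=x_n+\delta$ and $\gamma=\gamma(u)$. Apply Lemma~\ref{lem:cycle} to $K(b_2(0),t_1(\delta))$ and to $K(b_1(0),t_2(1-\delta))$, replacing the latter by $K(b_1(0),t_2(0))$ if $r=0$. We get
\begin{equation}\label{eq:ab}
\frac{L_{n+1}}u=\frac{\beta\varpi^\delta}{\gamma(px-r)},\qquad
\frac u{L_n}=\begin{cases}\alpha\gamma\varpi^{1-\delta}/(px+1-r),&r\ge1,\\-\alpha\gamma/x,&r=0.\end{cases}
\end{equation}

\subsection{Approximate solutions}
The \emph{size} $|A|$ of $b_i(j)$ and of $t_i(pj)$ is $|j|$. Let $o$ assign values to the outside variables, and extend it to the inside variables by $K$. We always require three conditions, as in Proposition~\ref{prop:hahn}:
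\begin{itemize}
\item the values in the class $\theta$ lie in $\varpi^\theta F$;
\item they vanish unless $\theta$ is occupied;
\item the offsets of the outside variables of valuation $\le s$ form a well-ordered set, for each $s$.
\end{itemize}
Put $v^*(A)=v(A)-8|A|$ for outside variables and $v^*(A)=v(A)+8|A|$ for inside ones. Let $v^*(o)$ be the infimum over the outside variables.

Solve each equation of \eqref{eq:F}, with $\gamma=\gamma(u)$, for its outside variable $A$. The difference of the two sides is the \emph{defect} at $A$, and we weight its valuation like that of $A$. We call $o$ an \emph{approximate solution for $u$ of radius $R$ and precision $E$} if $v^*(o)$ is finite, the outside variables of size $\ge R$ vanish, and the defects of size $<R$ have $v^*\ge v^*(o)+E$. Proposition~\ref{prop:hahn} gives one for $u=L$ with $R=E=\infty$.

\section{Folding at a centre}\label{sec:fold}

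Assume that $r\le(p+1)/2$ and $v(\alpha),v(\beta)\ge-\frac12$. Let $c$ be a centre of depth $N$, at distance $w$ from $n$. Assume that no centre between $c$ and the nearest centre $n-r/2$, inclusive, is deeper than $c$. Let $R>0$ satisfy:
\begin{equation}\label{eq:hyp}
\text{a centre $c'\ne c$ at distance $w'$ with $|x_{c'}-x_c|<w+2R$ has depth at most $w+2w'$.}
\end{equation}

\begin{theorem}\label{thm:fold}
Suppose that $w\ge\frac12$ and $N>2w$. Let $u'$ come from $u$ by a move at $c$ towards $n$, with $v(\gamma(u'))=O(w)$ and $v(\gamma(u))=O(N)$. Suppose that there is an approximate solution for $u$ of radius $R\ge d/8$ and precision $pd/20$, where $d\ge p^N-w$. Then there is one for $u'$ of radius $w/8$ and precision $pw/20$.
\end{theorem}

We treat $c\le n$. For $c>n$ one exchanges the two kinds. This replaces \eqref{eq:list} by $B_2,T_2,B_1,T_1$, and the arguments for $w\ge\frac12$ work with either list. The lemmas also allow $w<\frac12$, for later use.

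Put $x=x_c$ and $x'=px$. The \emph{site} $j\in\Q$ consists of
\[
b=b_1(j),\qquad b'=b_2(j-w),\qquad t=t_2(pj),\qquad t'=t_1(pj-pw).
\]
After subtracting $H/(p-1)$, the points of $b,b'$ are $j-\frac w2\pm\frac x2$, and those of $t,t'$ are $H+p(j-\frac w2)\pm\frac{x'}2$. Through these formulas we regard labels and differences of points as linear polynomials in independent variables $x,x',H$. The pure ones have the form $i$, $i\pm x$ or $i\pm x'$ with $i\in\Z$. The mixed ones have the form $\pm(H+l)\pm\frac x2\pm\frac{x'}2$ with $l\in c+\Z$.

The sites $0\le j<w$ form the \emph{wing}. There $b,t'$ are inside and $b',t$ are outside. For $c<n$, put $\kappa_0=K(b,b')$ and $\kappa_\infty=K(t',t)$, evaluated at the following site $j_c$. If $n-c=\frac12$, take $j_c=0$. Otherwise take $j_c=\frac w2$ for $c\in\Z$, and $j_c=\frac w2+\frac1{2(p-1)}$ for $c\notin\Z$. At every site, replace $b$ and $t'$ by
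\[
b^\sharp=b-\kappa_0b',\qquad t'^\sharp=t'-\kappa_\infty t .
\]
For $c=n$, put $\kappa_0=-\alpha/x$ and $\kappa_\infty=\beta/x'$. Replace $b$ as above, but keep $t'$ and replace $t$ by $t-\kappa_\infty t'$. In both cases let $K^\sharp$ be the interpolation matrix in the new variables.

Suppose that $n-c\ge1$. Choose $l_0$ attaining $M$, and let $\oo$ be the point $(x,x',H)=(0,0,-l_0)$. At $\oo$ the edges $B_1,B_2$ become $\mp w/2$, and $T_2,T_1$ become $-l_0\mp pw/2$. Order them, breaking ties by \eqref{eq:list}. Since $|l_0|<(p+1)w/2$, there are two possibilities.
\begin{itemize}
\item The two pairs interlace. Then put $\tau=0$ and $\wt=0$.
\item The order is $T_2,B_1,B_2,T_1$. Then put $\tau=1$ and $j_*=\frac w2+\frac{l_0}{p-1}$. Set $\wt=-1$ on $b,t$ at the sites $j\ge j_*$, and $\wt=1$ on $b',t'$ at the sites $j<j_*$. Set $\wt=0$ elsewhere.
\end{itemize}
If $n-c<1$, put $\wt=0$. On the new variables define $v^\sharp=v^*-M'\wt$.

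\begin{lemma}\label{lem:bound}
Let $A,A'$ lie at sites in $(-R,w+R)$.
\begin{enumerate}
\item $v(K(A,A'))\ge-8(|A|+|A'|)-C(N+w+1)$.
\item $v(K^\sharp(A,A'))+M'(\wt A'-\wt A)\ge-8(|A|+|A'|)-C(w+1)$.
\item If $w\le\frac12$ and the sites lie in $(-\frac1{16},w+\frac1{16})$, the left side of \textup{(2)} is at least $\min(0,v(\alpha),v(\beta))$.
\item If $n-c\ge1$, then
\[
v(\kappa_0)\ge v(\alpha)-N+(1-\tau)M'+O(w),\qquad v(\kappa_\infty)\ge v(\alpha)-N-1+(1+\tau)M'+O(w).
\]
Equality holds if $M<N$. The terms $O(w)$ are absent if $w\le\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Denominators.} By Lemma~\ref{lem:K}, an entry of $K$ is $1$, $\alpha$ or $\beta$ (according to the kinds), times an element of $\Z_p[x,x',H]$, divided by pure factors. The same holds for $K^\sharp$.

A pure label of $A$ is either an integer of absolute value at most $p|A|$, or a unit, or $\pm x_{c'}$ or $\pm px_{c'}$ for a centre $c'$ at distance at most $|A|$. These labels form two runs of consecutive numbers. If we omit a term of maximal valuation from a run, the rest has valuation at most $p|A|/(p-1)$. A pure $y-y'$ is described in the same way, with $|A|+|A'|$ in place of $|A|$. By \eqref{eq:hyp}, the factors other than $\pm x,\pm x'$ in the denominator of $K(A,A')$ have total valuation at most $7(|A|+|A'|)+3(w+1)$. In the situation of (3) they are units, because their integer parts are non-zero and smaller than $p$ in absolute value. This proves (1).

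\emph{$K^\sharp$ has no pole along $x=0$ or $x'=0$.} Work in the local ring at $x=0$. Let $\hat G(A)$ be $\Omega(A)^{-1}/\vartheta_i$ for inside variables and $\Omega(A)/\vartheta_i$ for outside ones. Thus $K(A,A')=\hat G(A')/(\hat G(A)(y-y'))$.

As the site increases, $\hat G(b)$ and $\hat G(b')$ meet the same walls, with labels congruent modulo $x$. The only exceptions are that $\hat G(b')$ acquires the factor $-x$ at $j=0$, and $\hat G(b)$ acquires the factor $x$ at $j=w$. So, up to a factor $\equiv1\bmod x$, the ratio $\hat G(b')/\hat G(b)$ equals
\[
-\kappa_0\ \ (j<0),\qquad x\kappa_0\ \ (0\le j<w),\qquad\kappa_0\ \ (j\ge w).
\]
For $w=0$ this is checked directly at $j=0$.

On the wing, the change of variables only replaces $K(b,b')$ by $K(b,b')-\kappa_0$, which is regular. For $j\ge w$ it combines two rows, and for $j<0$ two columns. Each combination has the form $C_1\phi(y_1)+C_2\phi(y_2)$. Here $\phi$ is $1/(y-y')$ as a function of one argument, $y_1-y_2=x$, and both $C_1+C_2$ and $xC_2$ are regular. So it is a regular combination of a value and a divided difference of $\phi$. This applies to a row and a column at the same time. The argument for $x'$ is identical.

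Thus $x$ and $x'$ may be cancelled from the denominators of $K^\sharp$. This proves (2) and (3) when $\wt=0$.

\emph{Orders at $\oo$.} Let $\tau=1$, and evaluate all points at $\oo$. Put $y_*=l_0/(p-1)$, the common value of the four points at the site $j_*$. Let $\chi$ be the indicator function of $[T_2,B_1)\cup[y_*,B_2)\cup[T_1,\infty)$. A label vanishes at $\oo$ exactly when its wall is at the edge $Q'$ itself. Counting the edges passed by each of the eight sorts of variable gives
\[
\ord_\oo\Omega(A)-\wt A=\chi(y)\ \ (A\text{ inside}),\qquad\ord_\oo\Omega(A')+\wt A'=1-\chi(y')\ \ (A'\text{ outside}).
\]
The sum of these is at least $0$, and it equals $1$ if $y=y'$. Hence $\ord_\oo K(A,A')\ge\wt A-\wt A'$.

For either value of $\tau$, the same count gives $\ord_\oo\kappa_0=-\tau=\wt b-\wt b'$ and $\ord_\oo\kappa_\infty=\tau=\wt t'-\wt t$. So the inequality also holds for $K^\sharp$. The factors $\alpha,\beta$ and the remaining denominators do not vanish at $\oo$. The actual values of $x,x',H+l_0$ have valuation at least $M'$. This proves (2) and (3) in general, and the inequalities in (4).

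Finally, apart from $\alpha$, the mixed labels in $\kappa_0$ and $\kappa_\infty$ have $|l|<n-c$, and each $l$ occurs at most twice. Suppose that $M<N$. Then the labels with $l=l_0$ have valuation exactly $M$, and the others have valuation at most $v(l-l_0)$. The latter contribute $O(w)$ in all, and nothing if $w\le\frac12$.
\end{proof}

Let $c<n$, and put $\gamma=\gamma(u)$ and $\sigma=-\gamma^2q^w\kappa_0\kappa_\infty$. The two equations \eqref{eq:F} at the site $j$ become
\begin{equation}\label{eq:site}
t=\lambda\gamma q^j(b^\sharp+\kappa_0b'),\qquad t'^\sharp=-\lambda\gamma^{-1}q^{j-w}\bigl((1-\sigma)b'+\gamma^2q^w\kappa_\infty b^\sharp\bigr).
\end{equation}
If $\sigma\ne1$, put $\tilde\gamma=\gamma/(1-\sigma)$, $\eps_b=\gamma\tilde\gamma q^w\kappa_\infty$ and $\eps_t=\gamma\tilde\gamma q^w\kappa_0$. Then \eqref{eq:site} is equivalent to
\begin{equation}\label{eq:star}
t+\eps_tt'^\sharp=\lambda\tilde\gamma q^jb^\sharp,\qquad t'^\sharp=-\lambda\tilde\gamma^{-1}q^{j-w}(b'+\eps_bb^\sharp).
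\end{equation}
Apart from the terms in $\eps_b$ and $\eps_t$, this is \eqref{eq:F} with $\tilde\gamma$ in place of $\gamma$. The next lemma shows that passing from $\gamma$ to $\tilde\gamma$ is, up to a small error, the move at $c$.

Put $\sigma_0=-u^2/P_c$. The move to the right requires $v(\sigma_0)\ge0$ and gives $u'=u/(1-\sigma_0)$. Assume that $u'\ne\infty$, and put
\[
D=v(\gamma(u')^2q^w),\qquad Y=v(u'^2/P_c)=v\bigl(\sigma_0/(1-\sigma_0)^2\bigr).
\]
For $n-c\ge1$ we consider two situations:
\begin{enumerate}
\item[(a)] $w\ge\frac12$ and $v(\gamma(u'))=O(w)$, so that $D=pw+O(w)$;
\item[(b)] $w=\delta$, $\alpha$ and $\beta$ are integral, and $v(\gamma(u'))=\delta-1+\rho$ with $\rho>0$, so that $D=2\rho+r-2$.
\end{enumerate}
In (b), all terms $O(w)$ below are zero. Using \eqref{eq:sep}, \eqref{eq:width} and \eqref{eq:ab} for the first inequality, we have
\begin{equation}\label{eq:Y}
Y\ge D-1+2M'-2N+O(w),\qquad v(1-\sigma_0)=\max(0,-\tfrac Y2),\qquad v\Bigl(\frac{\sigma_0}{1-\sigma_0}\Bigr)\ge\frac Y2 .
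\end{equation}

\begin{lemma}\label{lem:sigma}
The number $\tilde\gamma/\gamma(u')-1$ has valuation at least $(p/2-C)w$ in \textup{(a)}, and positive valuation in \textup{(b)}. The numbers $E_b=v(\eps_b)-\tau M'$ and $E_t=v(\eps_t)+\tau M'$ satisfy
\[
E_b+E_t\ge D,\qquad E_b\ge\min(\tfrac{D-1}2,D-1)+O(w),\qquad E_t\ge\min(\tfrac{D+1}2,D)+O(w).
\]
\end{lemma}

\begin{proof}
If $n=0$, then $\kappa_0=\kappa_\infty=\sigma_0=0$. So assume that $n>0$. We must bound $\Delta=(\sigma-\sigma_0)/(1-\sigma_0)$.

First let $n-c=1$. Lemma~\ref{lem:K} gives
\[
\kappa_0=-\frac\alpha x,\qquad\kappa_\infty=\frac{\alpha(h-c-px)(c+px)}{px(1-px)^2}=\frac{\alpha(c(h-c)+px^2)}{px(1-px)^2}.
\]
By \eqref{eq:ab} and Lemma~\ref{lem:width}, $\sigma=\sigma_0+(u/L_n)^2$. So $\Delta=uu'/L_n^2$ has valuation at least $2\rho$. From now on $n-c>1$, so that $D>1$.

Suppose that $N\le M+\lfloor w\rfloor$. Then $Y\ge D-1+O(w)>0$, so $v(\sigma_0)=Y$ and $v(\gamma)=v(\gamma(u'))$. Lemma~\ref{lem:bound}(4) gives $v(\sigma)\ge D-1+O(w)$. This bounds $\Delta$.

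Suppose that $N>M+\lfloor w\rfloor$. Then $c\ge1$, since otherwise $l=-c$ would give $M\ge N$. Let $y,y',py,py'$ be the four points at the site $j_c$. We have $(p-1)y=e_{c^-}$ and $(p-1)y'=h-e_{c^+}$. Let $S,S'$ be the sets of Lemma~\ref{lem:cycle}(1),(2) for the indices $c^-,c^+$. Both contain $y$ and $y'$. Moreover $S\setminus S'=\{py-i\}$ and $S'\setminus S=\{py'-i\}$, where $0\le i<c^+-c^-$.

Let $W$ be the part of the window in this class. Let $\Gamma$ be the ratio of the multipliers in \eqref{eq:frob} at $y$ and $y'$, with $u$ for $L$. For a set $X$ put
\[
\Phi(X)=\prod_{z\in X\setminus\{y,y'\}}\frac{y'-z}{y-z}\prod_{z\in X\setminus\{py,py'\}}\frac{py-z}{py'-z}.
\]
Lagrange's formula gives $\sigma=\Gamma\Phi(W)$. Lemma~\ref{lem:cycle} gives
\[
\sigma_0=-\Gamma\,[y:py]_S\,[py':y']_{S'}=\Gamma\,\Phi(S\cap S')\prod_i\frac{y'-py'+i}{y-py+i}.
\]
The sets $W$ and $S\cap S'$ differ only in points at sites of the wing. Hence $\sigma/\sigma_0$ is a product of ratios $z_1/z_2$ with $z_1\equiv z_2\bmod p^N$. Here $z_2$ is congruent modulo $p^N$ to a non-zero integer of absolute value at most $pw$, or to $\pm(H+l)$ with $|l|<n-c$. Thus $v(\sigma/\sigma_0-1)\ge N-M-\lfloor w\rfloor$. By \eqref{eq:Y}, $v(\Delta)\ge(D-1)/2+O(w)$.

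This proves the first assertion, and it shows that $\sigma$ is integral. Since $\eps_b\eps_t=-\sigma\tilde\gamma^2q^w$, we get $E_b+E_t\ge D$. If $M<N$, Lemma~\ref{lem:bound}(4) gives $E_t-E_b=1+O(w)$. If $M\ge N$, it gives $E_b\ge D-1+O(w)$ and $E_t\ge D+O(w)$, because $v(\gamma\tilde\gamma q^w)\ge D$.
\end{proof}

\begin{lemma}\label{lem:defect}
Suppose that $v(\gamma)=O(N+w+1)$, and that $o$ has radius $R\ge d/8$ and precision $pd/20$. Then the equations in the new variables hold at all sites in $(-R,w+R)$, with defects satisfying $v^\sharp\ge v^\sharp(o)+pd/20-C(N+w+1)$. In \textup{(a)} and \textup{(b)} this also applies to the form \eqref{eq:star}.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bound}(1), an old defect of size $\ge R$ at such a site has $v^*\ge v^*(o)+(p-17)R-C(N+w+1)$. The new defects at a site are combinations of the two old ones. The coefficients are products of boundedly many factors $\gamma^{\pm1},\tilde\gamma^{\pm1},\kappa_0,\kappa_\infty$, units, and non-negative powers of $q$. So their valuations are at least $-C(N+w+1)$. Likewise $v^\sharp(o)=v^*(o)+O(N+w+1)$.
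\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
Since $d\ge(p-1)N$, the equations \eqref{eq:star} hold with precision $pw$. By Lemma~\ref{lem:bound}(2), all variables at sites in $(-R,w+R)$ have $v^\sharp\ge v^\sharp(o)-Cw$. By Lemma~\ref{lem:sigma}, we may drop the terms in $\eps_b,\eps_t$ and replace $\tilde\gamma$ by $\gamma(u')$, keeping the precision $(p/2-C)w$.

The outside variables of size $\ge w/8$ then have $v^\sharp\ge v^\sharp(o)+(p/8-C)w$. Set them to zero. On variables of size $<w/8$ we have $K^\sharp=K$. So we have an approximate solution for $u'$ of radius $w/8$ and precision $(p/8-C)w$, except that precision is measured by $v^\sharp$ instead of $v^*$.

On these variables $\wt$ takes at most one non-zero value. If $\wt=0$ there, or if $M'\le pw/16$, we are done. Otherwise $\tau=1$, $M'>pw/16$, and $j_*<w/8$ or $j_*>7w/8$. Write the defect as $(1-\mathcal S)o$, where $\mathcal S$ is $K$ followed by \eqref{eq:F}. Put $j^+=j_*+p(j-j_*)$.

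\emph{Suppose that $j_*<w/8$.} Write $o=o_1+o_2$, where $o_2$ is the part on the variables $t$ at sites $j\ge j_*$. Write the defect as $\partial_1+\partial_2$ accordingly. If $v^\sharp(o_2)\le v^\sharp(o_1)$, then $v^*(o)=v^\sharp(o)-M'$, and $o$ itself works. So assume that $v^\sharp(o)=v^*(o_1)$.

Each such $t$ passes the label $\ell$ of $B_1$ that vanishes at $\oo$, and $v(\ell)\ge M'$. This label cancels only in the entry $K(b,t)$ with $b$ at the site $j^+$. That entry has valuation independent of $j$. Indeed, at each wall it changes by $(1\pm\ell/z)^{\pm1}$, where $z$ is congruent modulo $p^{M'}$ to a non-zero integer of valuation $O(w)$. So on these variables $\mathcal S$ agrees, up to entries of valuation $\ge M'-Cw$, with a shift $\mathcal C$ from $j$ to $j^+$. Its multiplier $s(j)$ has valuation linear and increasing in $j$.

If $\partial_2(j_*)\ne0$ and $v(1-s(j_*))>pw/16$, then the single variable $t$ at $j_*$ supports an approximate solution as required. Otherwise we solve $(1-\mathcal C)o_3=\partial_2$ with $v(o_3)\ge v(\partial_2)-pw/16$. At $j_*$, divide by $1-s(j_*)$. On any other orbit of $j\mapsto j^+$, solve forwards where $v(s)\ge0$ and backwards where $v(s)<0$, starting from the value $0$ where the sign changes (or at the last term). If $v(s)\ge0$ throughout, use the geometric series, which converges by well-ordering. The three conditions on $o$ are preserved.

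The defect of $o-o_3$ is $\partial_1+(\mathcal S-\mathcal C)o_3$. It has $v^*\ge v^*(o_1)+(p/16-C)w$, so $o-o_3$ works.

\emph{Suppose that $j_*>7w/8$.} Let $o_2$ be the part of $o$ on the variables $b'$ at sites $j<j_*$. The same argument, applied to the rows $t'$ at these sites, shows that $o_2(j)-s(j)o_2(j^+)$ equals the defect plus terms of valuation at least $v^*(o)+M'-Cw$. Now $v(s(j))$ increases with $j_*-j$.

On each orbit, a lower bound for the valuations of these differences is also one for $v(o_2)$. Where $v(s)\ge0$, this follows by induction from the end of the orbit. Where $v(s)<0$, solve for $o_2(j^+)$, iterate towards $j_*$, and use that $o_2$ is bounded. Hence $v^\sharp(o)\ge v^*(o)-Cw$. Since $v^*\ge v^\sharp$ on the defects, $o$ itself works.
\end{proof}

\section{The nearest centre}\label{sec:near}

Fix a folding of $L$. In the first case of Theorem~\ref{main}, let $n$ be the integer given there. In the second, let $n$ be whichever of $i-1,i$ is nearer to a centre. By Lemma~\ref{lem:cycle}(3) we may assume that $c_0$ is nearest to $n$. Then $r=2(n-c_0)\le(p+1)/2$. The final $u$ satisfies $v(u)\le v(L_{n+1})$, and also $v(u)>v(L_n)$ if $r\ge2$. Every centre other than $c_0$ has distance $w\ge\frac12$.

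Call a centre \emph{critical} if its depth exceeds $2w$. There are finitely many critical centres. Enlarge the initial list to an interval containing them and $c_0$, and insert the new centres in order of depth. They have $P_c=\infty$ or $P_c=0$, so their moves do not change $u$.

The moves after the one at $c_0$ go left, at centres of depth at most $2w$, by \eqref{eq:sep}. The mirror image of \eqref{eq:width} gives
\begin{equation}\label{eq:late}
v(P_c)>2v(L_{n+1})
\end{equation}
at those centres for which $P_c\ne0$. By descending induction, these moves multiply $u$ by elements of $1+\mm$. We may therefore omit them.

From now on, $u$ and $u'$ denote the values just before and just after the move at $c_0$. Also $N$ is the depth of $c_0$ and $x=x_{c_0}$. Note that $u\ne0,\infty$, because a move producing $0$ or $\infty$ forces its own centre to be the nearest one.

\begin{prop}\label{prop:run}
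Suppose that $\vartheta$ is chosen with $v(\alpha),v(\beta)\ge-\frac12$ and $|v(\gamma(u))|\le N+2$. Then there is an approximate solution for $u$ of precision $p(N+1)/40$ and of some radius $R\ge(N+1)/16$ satisfying \eqref{eq:hyp} for $c_0$.
\end{prop}

\begin{proof}
At any stage, let $d\ge\frac12$ be the least distance of a centre already used, with $d=\infty$ at the start. If the next centre $c$ has depth $N_c$ and distance $w$, then $p^{N_c}\le d+w$ by \eqref{eq:sep}. In particular $d\ge(N+1)/2$ just before $c_0$.

We claim that $|v(\gamma)|\le4d$ at every stage. This holds just before $c_0$. Suppose that it holds for the value $\gamma'$ just after the move at $c$, so that $|v(\gamma')|\le4\min(d,w)$. Then \eqref{eq:Y} gives $Y\ge(p-C)w-2N_c$. If $Y\ge0$, the value $\gamma$ before the move has the same valuation. Otherwise $|v(\gamma)|\le4w-Y/2\le N_c-w\le d$. This proves the claim, and shows that $|v(\gamma)|\le N_c+4w$.

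Now go forwards. We maintain an approximate solution of precision $pd/20$ and radius $R\ge d/8$, such that every critical centre at distance $<8R$ is still in the list. This holds at the start.

If $c$ is not critical, then $v(\sigma_0)\ge(p-C)w$. So the same $o$ and $R$ work after the move. The deleted centres are no nearer and no deeper than $c$, so none of them is critical.

If $c$ is critical or $c=c_0$, we check \eqref{eq:hyp}. If a centre $c'$ as in \eqref{eq:hyp} exists, then $w\le3R$. For critical $c\ne c_0$ this follows from $d\ge p^{N_c}-w$, and for $c_0$ from $1<w+2R$. Hence $w'<2w+2R\le8R$. So either $c'$ is not critical, or it is in the list and has depth at most $w+w'$ by \eqref{eq:sep}. This is \eqref{eq:hyp}. For $c\ne c_0$, Theorem~\ref{thm:fold} now continues the induction with $R=w/8$.
\end{proof}

We pass to the new variables for $c_0$, where $w=\delta$, and drop $\sharp$ from their names. In each case below, an outside variable at a site not in $J=(-\frac1{16},\delta+\frac1{16})$ is a combination of the inside variables at its site, with coefficients of valuation at least $p/16-C$. By Lemmas~\ref{lem:bound}(2) and \ref{lem:defect}, we may set these variables to zero. We obtain a non-zero family on the sites in $J$ which satisfies the equations with precision $p/60$. We shall only change the weights on valuations by bounded amounts, so the defects can be ignored.

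The \emph{height} $\eta$ of a variable of offset $j$ is $j$ for kind $1$, and $j+\delta$ for kind $2$. Its class is then $B_1+\eta$. Put $\hat A=A/\varpi^\eta\in F$, $\theta_0=(1+\delta)/2$ and $I=[\theta_0-1,\theta_0)$. Let $k_0(A)$ be the integer with $\eta-k_0\in I$. Call $A$ \emph{principal} if $k_0(A)=0$. All $b,b'$ at sites in $J$ are principal.

Normalise the solution of \eqref{eq:mom} on $S_i$ by $b_i(0)=t_i(0)=1$, in the old variables. By Lemma~\ref{lem:K}, the first has $t_2(-\delta)=\beta/(px-r)$ and the second has $b_1(\delta)=-\alpha/x=\kappa_0$. Their translates to a height $\eta\in I$ have no non-principal outside variables. So if all non-principal outside variables vanish, the four new variables of height $\eta$ satisfy
\begin{equation}\label{eq:princ}
t_1=b_1,\qquad t_2=b_2+\xi b_1,\qquad\text{where }\xi=\beta/(px-r)\text{ if }r\ge1,\quad\xi=0\text{ if }r=0.
\end{equation}

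\begin{lemma}\label{lem:final}
Let $\xi$ be integral, and let $g$ be an integral matrix of determinant $1$. Suppose that the principal outside $\hat A$ are integral and not all in $\mm$. Define the principal inside variables by \eqref{eq:princ}. Suppose that at each site each row of
\begin{equation}\label{eq:g}
\begin{pmatrix}\hat t'\\ \hat t\end{pmatrix}=\lambda g\begin{pmatrix}\hat b\\ \hat b'\end{pmatrix}
\end{equation}
holds modulo $\mm$ if its left side is principal, and has right side in $\mm$ if its left side has $k_0<0$. Put $G=g\left(\begin{smallmatrix}1&0\\-\xi&1\end{smallmatrix}\right)$ and $\nu=h-n+\lfloor(m+2n-h)/(p+1)\rfloor$, so that $\nu=\nu_{n+1}$ if $n<h$.
\begin{enumerate}
\item If $r=0$, then $\Vb\cong(\mu_{\bar\lambda}\oplus\mu_{\bar\lambda^{-1}})\omega^\nu$ and $\bar\lambda+\bar\lambda^{-1}=\operatorname{tr}\bar G$.
\item If $r\ge1$ and $\bar G_{11}\ne0$, then $\Vb\cong\mu_{\bar G_{11}^{-1}}\omega^\nu\oplus\mu_{\bar G_{11}}\omega^{h+m-\nu}$.
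\item If $r\ge1$ and $\bar G_{11}=0$, then $\Vb\cong\ind(\omega_2^{m+n+p(h-n)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work modulo $\mm$. Let $U_i=\sum_{\eta\in I}\hat t_iZ^\eta$, where $\hat t_i$ has height $\eta$. Then $U=(U_1,U_2)$ is a non-zero vector of Hahn series, and
\[
U(Z)\equiv\lambda\operatorname{diag}(Z^{-p\delta},Z^\delta)\,G\,U(Z^p)\pmod{Z^{\theta_0}}.
\]
Let $(s_1,s_2)Z^e$ be its lowest term. The class $B_1+e$ is occupied. In \eqref{eq:read} it corresponds to
\[
s=m+n+p(h-n)+(p^2-1)e=(p+1)\nu+r+(p^2-1)e .
\]
If $r=0$, then $e=0$ and $\lambda^{-1}$ is an eigenvalue of $G$. This gives (1).

Let $r\ge1$. The congruence forces $pe-p\delta\le e$. If $G_{11}s_1+G_{12}s_2\ne0$, then $U_1$ has order $pe-p\delta$. Hence $e=p\delta/(p-1)$, $s_2=0$ and $\lambda G_{11}=1$. Since $\nu+r\equiv h+m-\nu\bmod(p-1)$, we get (2).

Now let $G_{11}s_1+G_{12}s_2=0$. If $G_{11}\ne0$, then $s_2\ne0$ and $G_{21}s_1+G_{22}s_2=s_2/G_{11}$. Hence $e=pe+\delta$ and $\lambda=G_{11}$, which gives (2) again. If $G_{11}=0$, then $s_2=0$. The first row gives $\ord U_2=\delta+e/p$ and the second gives $\ord U_2=\delta+pe$. So $e=0$, which gives (3).
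\end{proof}

\section{The case $r\ge2$}\label{sec:2}

\begin{theorem}\label{thm:2}
Let $r\ge2$. If $v(L_n)<v(u')<v(L_{n+1})$, then $\Vb\cong\ind(\omega_2^{m+n+p(h-n)})$. If $v(u')=v(L_{n+1})$, then $\Vb$ contains $\mu_{\overline{u'/L_{n+1}}}\,\omega^{\nu_{n+1}}$.
\end{theorem}

By \eqref{eq:ab} we can choose $\vartheta$ so that $\alpha,\beta$ are integral and $v(\gamma(u'))=\delta-1+\rho$. Here $0<\rho<1$ in the first case and $\rho=1$ in the second. By \eqref{eq:Y}, $|v(\gamma(u))|\le N+2$. So Proposition~\ref{prop:run} applies, and we are in situation (b) of Lemma~\ref{lem:sigma}.

If $r\ge3$ or $\rho=1$, then $E_b,E_t>0$, and we put $\zeta=0$. Otherwise $E_t>0$, $E_b>\rho-1$ and $E_b+E_t>0$. So we can choose $0\le\zeta<1-\rho$ with $-E_b<\zeta<E_t$.

For a variable of offset $j$, put $k_1=\lfloor j-\delta/2\rfloor+1$ for kind $1$ and $k_1=\lfloor j+\delta/2\rfloor$ for kind $2$. Let $\psi$ be the sign of $k_1$. Let $\eta_0\in I$ and $\eta_1\in[\frac\delta2-1,\frac\delta2)$ be congruent to the height modulo $\Z$. Define
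\[
\tilde v(A)=v(A)-M'\wt A-\rho\eta_0-(1-\rho)\eta_1-\zeta\psi(A).
\]
This takes values in a discrete set. Normalise its minimum over the outside variables to be $0$. Call $A$ \emph{negligible} if $\tilde v(A)>0$.

\begin{lemma}\label{lem:inside}
The inside variables have $\tilde v\ge0$. The terms in $\eps_b,\eps_t$ make negligible contributions to \eqref{eq:star}.
\end{lemma}

\begin{proof}
Since $K^\sharp$ preserves classes, the case $\zeta=0$ follows from Lemma~\ref{lem:bound}(3).

Let $r=2$, so that $p\delta/2=1-\delta/2$. We claim that $K^\sharp(A,A')=0$ if $\psi(A)>\psi(A')$. If $\psi(A)=1$, then $A=b_1(j)$ with $j\ge\delta/2$. The only outside variable in its class with $\psi\le0$ is the principal one of kind $2$, and its entry vanishes by \eqref{eq:princ}. If $\psi(A')=-1$, then $A'=b_2(j)$ with $j<-\delta/2$. Its column is the solution on $S_2+j$. At sites in $J$, the non-zero inside variables of this solution are among the $t_2(j')$ with $j'\le j$ and the $t_1(j')$ with $j'\le j+\delta-1$. All of these have $\psi=-1$. This proves the claim.

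Finally, at every site $\psi(b)-\psi(b')=1$ and $\psi(t)-\psi(t')\le1$. So the two terms gain at least $E_b+\zeta>0$ and $E_t-\zeta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Consider an equation of \eqref{eq:star}, without its $\eps$-term, linking $A_b\in\{b,b'\}$ and $A_t\in\{t,t'\}$. Since $r\ge2$, the integers $k_0(A_t)$ and $k_1(A_t)-k_1(A_b)$ are $\ge0$ if $A_t$ is outside, and $\le0$ if $A_t$ is inside. Substituting $v(\tilde\gamma)=\delta-1+\rho$, we find that $\tilde v$ increases from the inside to the outside variable by at least
\[
\rho\,|k_0(A_t)|+(1-\rho-\zeta)\,|k_1(A_t)-k_1(A_b)| .
\]

Let $\rho<1$. The outside variable is negligible unless both integers vanish. In that case the heights are as in the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
inside&its height&outside&its height\\\hline
$b_1(j)$&$[0,\delta/2)$&$t_2(pj)$&$[\delta,\theta_0)$\\\hline
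$b_2(j)$&$[\delta,\theta_0)$&$t_1(pj)$&$[0,\delta/2)$\\\hline
$t_2(pj)$&$[\delta/2,\delta)$&$b_1(j)$&$[\theta_0-1,0)$\\\hline
$t_1(pj)$&$[\theta_0-1,0)$&$b_2(j)$&$[\delta/2,\delta)$\\\hline
\end{tabular}
\end{center}
A non-negligible inside variable needs a non-negligible outside variable in its class. So if an outside $b_i(j)$ is not negligible, neither is $b_{3-i}(pj)$. This is impossible, since the offsets are bounded. If an outside $t_i(j)$ is not negligible, neither is $t_{3-i}(j/p)$. By well-ordering, $j=0$. Thus the class of $T_1$ is occupied, and \eqref{eq:read} gives the first assertion.

Let $\rho=1$. An outside variable is negligible unless the $A_t$ in its equation is principal. The variables in such equations have $\wt=0$. Indeed, if $\tau=1$, then $(p-1)j_*$ and $(p-1)(w-j_*)$ are congruent to $-\delta$ modulo $\Z$, hence at least $1-\delta$; this forces $k_0(A_t)\ne0$ whenever $\wt A_t\ne0$. Discard the negligible outside variables. Then Lemma~\ref{lem:final} applies with
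\[
g=\begin{pmatrix}0&-1/g_0\\g_0&0\end{pmatrix},\qquad g_0=\tilde\gamma\varpi^{-\delta}.
\]
By \eqref{eq:ab} and Lemma~\ref{lem:sigma}, $G_{11}=\xi/g_0\equiv L_{n+1}/u'\bmod\mm$.
\end{proof}

\section{The case $r=1$}\label{sec:1}

In this section and the next, put
\[
\Lambda=\frac u{L_{c_0^-}}+\frac{L_{c_0^+}}u=\frac{L_{n+1}}{u'} .
\]
This number is integral.

\begin{theorem}\label{thm:1}
Let $r=1$. If $\bar\Lambda=0$, then $\Vb\cong\ind(\omega_2^{m+n+p(h-n)})$. Otherwise $\Vb$ contains $\mu_{\bar\Lambda^{-1}}\omega^{\nu_{n+1}}$.
\end{theorem}

\begin{proof}
Put $s=u/L_n$. The symmetry of Lemma~\ref{lem:cycle}(3) inverts $s$ and preserves $\Lambda$. It also preserves the assertion. Indeed, $\nu_{n-1}+\nu_{n+1}\equiv h+m\bmod(p-1)$, and the exponents of $\omega_2$ for $n-1$ and $n$ are conjugate. Proposition~\ref{prop:run} does not involve the move at $c_0$. So we may assume that $s$ is integral.

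Put $\ell=L_{n+1}/L_n$. For $n\ge1$, Lemma~\ref{lem:width} shows that $x\ell\in\Z_p$ and
\[
\frac{L_n}{L_{n-1}}-(1-\ell)=\frac{p(1-x+2x\ell)}{1+px}.
\]
Hence
\begin{equation}\label{eq:Lam}
s+(1-s^2)L_{n+1}/u\equiv\Lambda\pmod p .
\end{equation}
This also holds for $n=0$, where $s=0$.

Choose $\vartheta$ so that $g_0=\gamma(u)\varpi^{-\delta}$ has valuation $\min(v(1-s^2),N)$. By \eqref{eq:ab}, $\alpha=-xs/g_0$ is integral and $\xi=g_0L_{n+1}/u$. If $v(g_0)=v(1-s^2)$, then $\xi$ and $\beta$ are integral by \eqref{eq:Lam}. Otherwise $\alpha$ is a unit, and $\beta=n(h-n)/\alpha$ is again integral. So Proposition~\ref{prop:run} applies.

Lemma~\ref{lem:K} gives $\kappa_0=-\alpha/x$ and $\kappa_\infty=-\alpha/(px)$. Hence $\sigma=s^2$, and \eqref{eq:site} is \eqref{eq:g} with the integral matrix
\[
g=\begin{pmatrix}s&-(1-s^2)/g_0\\g_0&s\end{pmatrix}.
\]
Normalise the minimum of $v_0(A)=v(\hat A)+k_0(A)$ over the outside variables to be $0$. The difference $v_0-v$ depends only on the class. So the inside variables have $v_0\ge0$, by Lemma~\ref{lem:bound}(3).

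By \eqref{eq:g}, the non-principal outside variables have $v_0\ge1$, so \eqref{eq:princ} holds modulo $\mm$. Variables with $k_0<0$ have $\hat A\in\mm$. Thus Lemma~\ref{lem:final} applies, and $G_{11}$ is the left side of \eqref{eq:Lam}.
\end{proof}

\section{The case $r=0$}\label{sec:0}

\begin{theorem}\label{thm:0}
Let $r=0$. Then $\Vb\cong(\mu_{\bar\lambda}\oplus\mu_{\bar\lambda^{-1}})\omega^{\nu}$, where $(p+1)\nu=m+n+p(h-n)$ and $\bar\lambda+\bar\lambda^{-1}=\bar\Lambda$.
\end{theorem}

\begin{proof}
Choose $\vartheta$ so that $\gamma=\gamma(u)$ is a unit. By \eqref{eq:ab}, $\alpha=-xu/(\gamma L_n)$ and $\beta=px\gamma L_{n+1}/u$. If both terms of $\Lambda$ are integral, so are $\alpha$ and $\beta$. Otherwise the two terms have the same valuation, so $v(\beta)=v(\alpha)+1$. As $\alpha\beta\in\Z$, we get $v(\alpha)\ge-\frac12$. So Proposition~\ref{prop:run} applies.

Since $\gamma\kappa_0+\kappa_\infty/\gamma=\Lambda$, the equations \eqref{eq:F} become \eqref{eq:g} with
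\[
g=\begin{pmatrix}0&-1/\gamma\\\gamma&\Lambda\end{pmatrix}.
\]
Normalise $v_0$ as in Section~\ref{sec:1}, and let $e$ be its minimum over the non-principal outside variables. By Lemma~\ref{lem:bound}(3), \eqref{eq:princ} holds up to errors with $v_0\ge e-\frac12$. Then \eqref{eq:g} gives $e\ge1+\min(0,e-\frac12)$, so $e\ge1$. Hence \eqref{eq:princ} holds modulo $\mm$. Variables with $k_0<0$ have $v(\hat A)\ge\frac12$. Now apply Lemma~\ref{lem:final}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Combine the reductions of Section~\ref{sec:near} with Theorems~\ref{thm:2}, \ref{thm:1} and \ref{thm:0}, and use $\det\Vb=\omega^{h+m}$. When $r=0$ and $\bar\Lambda=0$, the representation in Theorem~\ref{thm:0} is $\ind(\omega_2^{(p+1)\nu})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
No centre is an integer, so the first case of Theorem~\ref{main} always gives an irreducible representation. The $L_i$ are rational. So we are in that case unless some move changes $v(u)$.

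At the first such move, $v(P_c)=2v(u)$ is odd. Let $N$ be the depth of $c$ and $n=c+\frac12$. By Lemma~\ref{lem:width},
\[
v(L_{c^+}/L_{c^-})=v\bigl(n(h-n+1)\bigr)+v\bigl((n-1)(h-n)\bigr)-2N .
\]
In each of the two products, the factors differ by $h-2c$. Since the total is odd, one product has valuation greater than $2N$, and the total is positive. Hence $u/L_{c^-}+L_{c^+}/u\in\mm$. Moving right gives $v(u')<v(L_{c^+})$. By \eqref{eq:late}, all later moves go left and preserve the valuation. So we are again in the first case.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Weight $2$}
Let $k=2$ and $2\le m\le p-1$. There is no folding, $\nu_1=1$ and $L_1=1/p$. The reduction is $\ind(\omega_2^{m+p})$ for $v(L)<-1$ and $\ind(\omega_2^{m+1})$ for $v(L)>-1$. For $v(L)=-1$ it is $\mu_\lambda\omega\oplus\mu_{\lambda^{-1}}\omega^m$ with $\lambda=\overline{pL}$. On inertia, these are the three possibilities found by Savitt \cite{Sav05}.

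\subsection{Weight $4$}
Let $k=4$ and $m=1$. There is one move, at $c=1$, and
\[
L_1=\frac1{2p(p+1)^2},\qquad L_2=-\frac1{p^2},\qquad L_3=\frac{2(p+1)^2}{p(p+2)} .
\]
With $\Lambda=2p(p+1)^2L-1/(p^2L)$, Theorem~\ref{main} gives the following table.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}\hline
$L$&$\Vb$\\\hline
$v(L)<-1,\ v(\Lambda)\ge0$&$(\mu_\lambda\oplus\mu_{\lambda^{-1}})\omega^2,\quad\lambda+\lambda^{-1}=\bar\Lambda$\\\hline
$v(L)<-1,\ v(\Lambda)<0$&$\ind(\omega_2^{p+3})$\\\hline
$v(L)=-1$&$\mu_\lambda\omega\oplus\mu_{\lambda^{-1}}\omega^3,\quad\lambda=\overline{pL}$\\\hline
$v(L)>-1$&$\ind(\omega_2^4)$\\\hline
\end{tabular}
\end{center}
The first row describes two closed discs inside the circle $v(L)=-3/2$.

\subsection{A deep centre}
Let $c\notin\Z$ be a deepest centre in $[1,h-1]$, of depth $N\ge1$, with $p\nmid4c^2-1$. By Lemma~\ref{lem:width}, $v(L_{c^+}/L_{c^-})=-2N$. Write $L=s\sqrt{-P_c}$. Then $L/L_{c^-}+L_{c^+}/L$ is a unit times $p^{-N}(s-1/s)$. So the reduction is irreducible for $v(s-1)>N$, and reducible for $v(s-1)=N$.

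\begin{thebibliography}{BGR18}

\bibitem[BL22]{BL22} J. Bergdall and B. Levin, \textit{Reductions of some two-dimensional crystalline representations via Kisin modules}, Int. Math. Res. Not. (2022), 3170--3197.

\bibitem[BLL23]{BLL23} J. Bergdall, B. Levin and T. Liu, \textit{Reductions of $2$-dimensional semistable representations with large $\mathcal L$-invariant}, J. Inst. Math. Jussieu \textbf{22} (2023).

\bibitem[BLZ04]{BLZ04} L. Berger, H. Li and H. J. Zhu, \textit{Construction of some families of $2$-dimensional crystalline representations}, Math. Ann. \textbf{329} (2004), 365--377.

\bibitem[BGR18]{BGR18} S. Bhattacharya, E. Ghate and S. Rozensztajn, \textit{Reductions of Galois representations of slope $1$}, J. Algebra \textbf{508} (2018), 98--156.

\bibitem[Bre03]{Bre03} C. Breuil, \textit{Sur quelques repr\'esentations modulaires et $p$-adiques de $\mathrm{GL}_2(\mathbf Q_p)$. II}, J. Inst. Math. Jussieu \textbf{2} (2003), 23--58.

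\bibitem[BM02]{BM02} C. Breuil and A. M\'ezard, \textit{Multiplicit\'es modulaires et repr\'esentations de $\mathrm{GL}_2(\mathbf Z_p)$ et de $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ en $\ell=p$}, Duke Math. J. \textbf{115} (2002), 205--310.

\bibitem[BG09]{BG09} K. Buzzard and T. Gee, \textit{Explicit reduction modulo $p$ of certain two-dimensional crystalline representations}, Int. Math. Res. Not. (2009), 2303--2317.

\bibitem[CG23]{CG23} A. Chitrao and E. Ghate, \textit{Reductions of semi-stable representations using the Iwahori mod $p$ Local Langlands Correspondence}, arXiv:2311.03740.

\bibitem[CDN22]{CDN} P. Colmez, G. Dospinescu and W. Nizio\l, \textit{Correspondance de Langlands locale $p$-adique et anneaux de Kisin}, arXiv:2204.11217.

\bibitem[CF00]{CF00} P. Colmez and J.-M. Fontaine, \textit{Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. \textbf{140} (2000), 1--43.

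\bibitem[Fon94]{Fon94} J.-M. Fontaine, \textit{Le corps des p\'eriodes $p$-adiques}, Ast\'erisque \textbf{223} (1994), 59--111.

\bibitem[GM09]{GM09} E. Ghate and A. M\'ezard, \textit{Filtered modules with coefficients}, Trans. Amer. Math. Soc. \textbf{361} (2009), 2243--2261.

\bibitem[Ked01]{Ked01} K. Kedlaya, \textit{Power series and $p$-adic algebraic closures}, J. Number Theory \textbf{89} (2001), 324--339.

\bibitem[LLLM23]{LLLM} D. Le, B. V. Le Hung, B. Levin and S. Morra, \textit{Local models for Galois deformation rings and applications}, Invent. Math. \textbf{231} (2023), 1277--1488.

\bibitem[LTXZ23]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \textit{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem[Poo93]{Poo93} B. Poonen, \textit{Maximally complete fields}, Enseign. Math. \textbf{39} (1993), 87--106.

\bibitem[Roz20]{Roz20} S. Rozensztajn, \textit{On the locus of $2$-dimensional crystalline representations with a given reduction modulo $p$}, Algebra Number Theory \textbf{14} (2020).

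\bibitem[Sav05]{Sav05} D. Savitt, \textit{On a conjecture of Conrad, Diamond, and Taylor}, Duke Math. J. \textbf{128} (2005), 141--197; corrected version, arXiv:math/0404327.

\end{thebibliography}
\end{document}
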